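# The exceptions to Littlewood's conjecture over $\mathbb F_q((1/t))$ have Hausdorff dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite field $\mathbb F_q$, we prove that the exceptions to Littlewood's conjecture over $\mathbb F_q((1/t))$ form a set of Hausdorff dimension zero. We prove the same for the $t$-adic Littlewood conjecture. These are the positive characteristic analogues of theorems of Einsiedler–Katok–Lindenstrauss and Einsiedler–Kleinbock. The real proofs rest on the absence of compactly supported invariant measures of positive entropy. We show that in positive characteristic such measures exist, but that they cannot arise from exceptions to either conjecture. We also use Frobenius to construct non-algebraic invariant measures for the diagonal group.

## 1. Introduction

Let $q$ be a power of a prime $p$, and let $k=\mathbb F_q((1/t))$ with $|t|=q$. Write $\|\alpha\|$ for the distance from $\alpha\in k$ to $\mathbb F_q[t]$, and put $|Q|_t=q^{-\operatorname{ord}_tQ}$. With infima over nonzero $Q\in\mathbb F_q[t]$, define

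$$E=\{(\alpha,\beta)\in k^2:\inf_Q|Q|\,\|Q\alpha\|\,\|Q\beta\|>0\},\qquad E_t=\{\alpha\in k:\inf_Q|Q|\,|Q|_t\,\|Q\alpha\|>0\}.$$

These are the exceptional sets for the function field Littlewood problem of Davenport and Lewis [DL] and for the $t$-adic problem of de Mathan and Teulié [dMT].

### Previous results

Over $\mathbb R$, the corresponding sets have Hausdorff dimension zero [EKL, EK].

Over $\mathbb F_q$, it is unknown whether $E$ is empty; see [Ho]. The set $E_t$ is nonempty in characteristic $3$, by Adiceam, Nesharim and Lunnon [ANL]. After work of Garrett–Robertson [GR] and Adiceam–Badziahin [AB], Lai and Sprang [LS] proved that it is nonempty for every odd $q$. Badziahin, Pavlenkov and Zorin [BPZ] showed that it then has infinite Hausdorff measure for certain logarithmic gauges.

Both sets have measure zero, since their coordinates are badly approximable. I know of no earlier nontrivial upper bound for their dimensions. Einsiedler, Lindenstrauss and Mohammadi [ELM] classified the relevant measures of positive entropy. As recorded in [AB, §1.1], that classification left open whether $E$ and $E_t$ have dimension zero.

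A related question concerns bounded orbits of the diagonal group $A$ on $\mathrm{SL}_d(k)/\mathrm{SL}_d(\mathbb F_q[t])$. Over $\mathbb R$, the conjecture of Cassels–Swinnerton-Dyer [CSD] and Margulis says that such orbits are closed when $d\ge3$. Huang and Shi [HS] found a bounded non-closed orbit for $d=4$ in characteristic $3$.

### New results

**Theorem A.** *For every $q$, the set $E$ is a countable union of compact sets of upper box dimension zero. In particular $\dim_HE=0$.*

Hence, for all $\alpha$ outside a set of dimension zero, Littlewood's conjecture holds for $(\alpha,\beta)$ for every $\beta$.

**Theorem B.** *For every $q$, the set $E_t$ is a countable union of compact sets of upper box dimension zero. In particular $\dim_HE_t=0$.*

**Theorem C.** *Let $d\ge3$ and $X=\mathrm{SL}_d(k)/\mathrm{SL}_d(\mathbb F_q[t])$.*

1. *For every $q$, there are uncountably many bounded non-closed $A$-orbits in $X$. There is also a compactly supported $A$-invariant probability measure of positive entropy.*
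2. *If $p\nmid d$, there is a nonempty compact $A$-invariant subset of $X$ that contains no compact $A$-orbit and supports no almost homogeneous measure (defined in Theorem 2.1).*

Part 1 disproves the function field Cassels–Swinnerton-Dyer conjecture for all $q$ and all $d\geq 3$. It also shows that the argument of [EKL] cannot be transferred directly. Part 2 shows that the entropy hypothesis in [ELM] cannot be removed. We do not decide whether $E$ is empty.

### The method

The plan has a parallel in Rowland and Yassawi's study of linear cellular automata [RY]. They regard a sequence as the first row of a two-dimensional spacetime diagram, and obtain invariant measures from that diagram. Such a measure may collapse onto periodic configurations. They prevent this by bounding repetitions uniformly over all rows.

Here the first row is a measure $\nu$ built from the exceptional set, and the later rows are its translates $b^n\nu$. A countable family of compact algebraic sets replaces the periodic configurations. Our main step, Theorem 4.1, is a uniform bound on the time spent near any one of these sets. Its proof uses a drift argument in the spirit of [EM, BQ], and magnification of conditional measures as in [HoS].

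Theorem C(2) transplants the Frobenius construction of nested invariant sets from [KS] and [RY, §5.2].

## 2. Preliminaries

Fix $d\ge3$ and $\theta\in k$ with $|\theta|=q$, so that $k=\mathbb F_q((1/\theta))$. We take $\theta=t$ except in the proof of Theorem B. Put

$$G=\mathrm{SL}_d(k),\qquad \Gamma=\mathrm{SL}_d(\mathbb F_q[\theta]),\qquad X=G/\Gamma .$$

We view $X$ as a space of $\mathbb F_q[\theta]$-lattices in $k^d$, and use maximum norms. By Mahler's criterion, the lattices with no nonzero vector shorter than a given constant form a compact set.

Let $B(\rho)=\{s\in k:|s|\le\rho\}$ and $O=B(1)$. For $\rho<1$, the group $G(\rho)=\{h\in G:|h-1|\le\rho\}$ is compact, open, and normal in $\mathrm{SL}_d(O)$. For $H\le G$, put $H(\rho)=H\cap G(\rho)$.

Let $A\le G$ be the diagonal group. An element of $A$ is *regular* if its entries have distinct absolute values. Write

$$u_{ij}(s)=1+sE_{ij},\quad u=u_{12},\quad U=u(k),\quad \chi(a)=a_1/a_2,\quad g=\operatorname{diag}(t,t^{-1},1,\dots,1).$$

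Let $M$ be the centralizer of $g$. Let $N^+$ be the unipotent group with free entries $(1,2),(1,i),(i,2)$ for $i\ge3$, and let $N^-$ be its transpose. Conjugation by $g$ multiplies the free entries of $N^\pm$ by $t^{\pm1}$ or $t^{\pm2}$. Gaussian elimination gives $G(\rho)=N^+(\rho)N^-(\rho)M(\rho)$.

The following is the only deep input to Theorems A and B.

**Theorem 2.1** ([ELM, Theorem 1.1]). *Let $\mu$ be an $A$-invariant ergodic probability measure on $X$ with $h_\mu(a)>0$ for some $a\in A$. Then $\mu$ is almost homogeneous, meaning that*
$$\mu=\int_{A/(A\cap\Sigma)}a_*m\,da .$$
*Here $\Sigma\le G$ is closed, $A\cap\Sigma$ is cocompact in $A$, and $m$ is a $\Sigma$-invariant probability measure on a closed $\Sigma$-orbit.*

### Entropy along $U$

Let $\Omega\subset X$ be compact and $\mathrm{SL}_d(O)$-invariant. Choose $\rho=q^{-r}<1$ so that $G(\rho)$ acts freely on $\Omega$.

Disintegrate a probability measure $\lambda$ on $\Omega$ along the orbits of the compact group $U(\rho)$. The conditional measure at $x$ is the image under $s\mapsto u(s)x$ of a probability measure $m_x$ on $B(\rho)$. Define

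$$h_U(\lambda)=-\int\log m_x\big(B(\rho/q^2)\big)\,d\lambda(x).$$

Let $\mathcal P$ be the partition into $G(\rho/q^2)$-orbits. For $\eta\le\rho$, let $\mathcal P_\eta$ be the partition into $U(\rho)G(\eta)$-orbits. On $\Omega$ these are finite partitions into clopen sets. As $\eta\to0$, the partitions $\mathcal P_\eta$ increase to the $\sigma$-algebra $\mathcal B$ of $U(\rho)$-invariant Borel sets. Hence

$$h_U(\lambda)=H_\lambda(\mathcal P\mid\mathcal B)=\inf_\eta H_\lambda(\mathcal P\mid\mathcal P_\eta).\tag{1}$$

**Lemma 2.2.**

(a) *The function $h_U$ is concave and upper semicontinuous.*

(b) *If $b\in A$, $\chi(b)=1$, and both $\lambda$ and $b\lambda$ live on $\Omega$, then $h_U(b\lambda)=h_U(\lambda)$.*

(c) *If $\lambda$ is invariant under $a\in A$ with $\chi(a)=t^2$, then $h_\lambda(a)\ge h_U(\lambda)$.*

*Proof.* Part (a) follows from (1). Part (b) holds because $b$ commutes with $U$. For (c), the cells of $a^n\mathcal P$ are $U(\rho)$-invariant when $n\ge1$. Therefore
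$$h_\lambda(a)\ge H_\lambda\Big(\mathcal P\,\Big|\,\bigvee_{n\ge1}a^n\mathcal P\Big)\ge H_\lambda(\mathcal P\mid\mathcal B).\qquad\square$$

## 3. Special sets

Call $Z\subset X$ *special* if $Z=AW$, where $W$ is a compact orbit of a closed subgroup $\Sigma\le G$ and $A'=A\cap\Sigma$ is cocompact in $A$. Special sets are compact. Every compactly supported almost homogeneous measure has a special set as its support.

Fix such $Z,W,\Sigma$. The group $\Sigma$ has a cocompact lattice, so it is unimodular. By cocompactness of $A'$, any pattern of equalities and strict inequalities among $|a_1|,\dots,|a_d|$ that occurs in $A$ also occurs in $A'$. Put

$$\Lambda_{ij}=\{s\in k:u_{ij}(s)\in\Sigma\}.$$

This is a closed additive group, preserved by multiplication by $a_i/a_j$ for $a\in A'$.

The first lemma is the first step of Willis's construction of tidy subgroups [Wi].

**Lemma 3.1.** *Let $a\in A'$. There are arbitrarily small compact open subgroups $V\le\Sigma$, each with a closed subgroup $V_+$, such that*
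$$a^{-1}V_+a\subset V_+,\qquad a^nV\subset Va^nV_+\quad(n\ge1).$$

*Proof.* Take a small compact open subgroup $V_0\le\Sigma$. Put $V_m=\bigcap_{j=0}^ma^jV_0a^{-j}$ and $V_+=\bigcap_mV_m$. By compactness, $aV_ma^{-1}\subset V_0\,aV_+a^{-1}$ for some $m$. Let $V=V_m$.

In this inclusion, the factor from $V_0$ necessarily lies in $V_0\cap aVa^{-1}\subset V$. This proves the case $n=1$, and induction gives the rest. $\square$

**Lemma 3.2.** *There is $\rho_1\in(0,1)$ with the following properties.*

(a) *If $h\in G(\rho_1)$ and $hW\cap W\ne\emptyset$, then $h\in\Sigma$.*

(b) *If $h\in\Sigma(\rho_1)$ and $i\ne j$, then $h_{ij}/h_{ii}$ and $h_{ij}/h_{jj}$ belong to $\Lambda_{ij}$.*

*Proof.* (a) Suppose $h_n\to1$ and $h_nw_n=w_n'$ with $w_n,w_n'\in W$. Pass to a subsequence with $w_n\to w$. Since $W$ is a closed orbit, $w_n=\sigma_nw$ and $w_n'=\sigma_n'w$ with $\sigma_n,\sigma_n'\to1$ in $\Sigma$. The stabilizer of $w$ is discrete, so $h_n=\sigma_n'\sigma_n^{-1}$ for large $n$.

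(b) Choose $a\in A'$ such that the numbers $|a_j|$, $j\ne i$, are equal and smaller than $|a_i|$. Take $V$ from Lemma 3.1, and let $h\in V$.

For every $n$ there is $v_n\in V_+$ with $a^nhv_n^{-1}a^{-n}\in V$. Let $v$ be a limit point of the $v_n$. Then the off-diagonal entries in row $i$ of $hv^{-1}$ vanish.

Since $a^{-n}va^n$ is bounded for $n\ge0$, we can write $v=v'v''$, with $v'$ block diagonal and $v''=\prod_{j\ne i}u_{ij}(s_j)$. Powers of units of $O$ return simultaneously and arbitrarily close to $1$. So a subsequence of $a^{-n}va^n$ converges to $v'$. Hence $v',v''\in\Sigma$.

Comparing rows gives $s_j=h_{ij}/h_{ii}$. Now choose $c\in A'$ with $|c_i|=|c_j|$ smaller than the absolute values of all its other entries. A subsequence of $c^nv''c^{-n}$ converges to $u_{ij}(s_j)$, so $s_j\in\Lambda_{ij}$.

This argument used only that $\Sigma$ is closed and contains $A'$. Applying it to the transposed group gives the assertion about $h_{ij}/h_{jj}$. $\square$

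**Lemma 3.3.** *After replacing $(\Sigma,W)$ by $(c\Sigma c^{-1},cW)$ for some $c\in A$, we have $\Lambda_{12}=\Lambda_{21}=\ell$, where $\ell$ is either $\{0\}$ or an infinite closed subfield of $k$. In the second case, $\Lambda_{1i}=\Lambda_{2i}$ and $\Lambda_{i1}=\Lambda_{i2}$ are $\ell$-vector spaces for $i\ge3$.*

*Proof.* Commutators give

$$\Lambda_{ij}\Lambda_{jm}\subset\Lambda_{im}\qquad(i,j,m\text{ distinct}).\tag{2}$$

Suppose $\Lambda_{12}\ne0=\Lambda_{21}$. Let $I=\{2\}\cup\{j:\Lambda_{2j}\ne0\}$, so that $1\notin I$. By (2) and Lemma 3.2(b), every $h\in\Sigma(\rho_1)$ has $h_{ij}=0$ for $i\in I$, $j\notin I$.

Take $a\in A'$ with $|a_i|$ constant on $I$, and constant and smaller off $I$. Conjugation by $a$ maps $\Sigma(\rho_1)$ into itself. The image is proper, because $a$ contracts $u(\Lambda_{12})$. This contradicts unimodularity. By symmetry, $\Lambda_{12}$ and $\Lambda_{21}$ are both zero or both nonzero.

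Assume they are nonzero, and put
$$\ell=\{\lambda\in k:\lambda\Lambda_{12}\subset\Lambda_{12},\ \lambda\Lambda_{21}\subset\Lambda_{21}\}.$$
This closed ring contains $\mathbb F_p((\tau))$ for some $\tau\in\chi(A')$ with $|\tau|<1$. Since $k$ is finite over that field, $\ell$ is a local field.

We claim that $se\in\ell$ for all nonzero $s\in\Lambda_{12}$ and $e\in\Lambda_{21}$. Scaling by powers of $\tau$, we may assume that $s,e$ are small. With $z=1+se$,
$$u_{12}(s)u_{21}(e)=u_{21}(e/z)\operatorname{diag}(z,z^{-1},1,\dots,1)\,u_{12}(s/z).$$
By Lemma 3.2(b), the two outer factors on the right lie in $\Sigma$. Hence so does the middle one, and $z^2\in\ell$.

If $p$ is odd, then $4se=(1+se)^2-(1-se)^2\in\ell$.

If $p=2$, we have shown that $\Lambda_{12}\Lambda_{21}\subset\ell^{1/2}$. Multiplying $s/z$ and $e/z$ by $z^2$ also gives $s^2e\in\Lambda_{12}$ and $se^2\in\Lambda_{21}$. Suppose $se\notin\ell$. Then $\ell^{1/2}=\ell+\ell se$, because $[\ell^{1/2}:\ell]=2$. It follows that $\Lambda_{12}=s\ell^{1/2}$ and $\Lambda_{21}=e\ell^{1/2}$. This contradicts the definition of $\ell$ and proves the claim.

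The claim gives $\Lambda_{12}=s\ell$ and $\Lambda_{21}=s^{-1}\ell$. Conjugate by an element $c\in A$ with $\chi(c)=s^{-1}$, which exists since $d\geq3$. The last assertion follows from (2). $\square$

**Lemma 3.4.** *There are only countably many special sets. Each contains a point fixed by a regular element of $A$.*

*Proof.* Fix a regular $a\in A'$. Choose $\eta=q^{-m}$ so small that $G(\eta)\,aG(\eta)a^{-1}$ contains no nontrivial element fixing a point of $W$. Take $V\subset G(\eta)$ from Lemma 3.1.

Split $W$ into its finitely many $V$-orbits $W_i$. Form a graph with an edge $i\to j$ whenever $aW_i\cap W_j\neq\emptyset$. Label the vertex $i$ by the $G(\eta)$-orbit $O_i$ containing $W_i$.

Every bi-infinite path $(i_n)$ is followed by some $w\in W$, in the sense that $a^nw\in W_{i_n}$ for all $n$. To see this, suppose $w$ follows a finite part of the path ending at time $n$. There is $v\in V$ with $ava^nw\in W_{i_{n+1}}$. Since $aV\subset VaV_+$, we may take $v\in V_+$. Then $a^{-n}va^nw$ follows the same part of the path and one further step. Compactness completes the argument.

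Let $S$ be the set of $y\in X$ for which some path satisfies $a^ny\in O_{i_n}$ for all $n\in\mathbb Z$. Clearly $W\subset S$.

Conversely, let $y\in S$, and let $w\in W$ follow the same path. Write $a^ny=h_na^nw$ with $h_n\in G(\eta)$. The choice of $\eta$ gives $h_{n+1}=ah_na^{-1}$. Thus all conjugates $a^nh_0a^{-n}$ are bounded, and $h_0$ is diagonal. Therefore $AS=Z$.

The set $S$ depends only on the finite labelled graph and on $a$ modulo $A(\eta)$. There are countably many choices of these data.

Finally, the graph has a cycle, say of length $N$. If $w$ follows the corresponding periodic path, the preceding argument gives $a^Nw=cw$ with $c\in A(\eta)$. So the regular element $c^{-1}a^N$ fixes $w$. $\square$

**Corollary 3.5.** *Let $\mu$ be a probability measure on $\Omega$ with $h_U(\mu)>0$. Suppose $\mu$ is invariant under a closed cocompact subgroup $A_0\le A$ containing an element $a$ with $\chi(a)=t^2$. Then $\mu(Z)>0$ for some special set $Z$.*

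*Proof.* The average $\bar\mu$ of $\mu$ over $A/A_0$ is compactly supported and $A$-invariant. Entropy is affine under integrals of invariant measures, so $h_{\bar\mu}(a)=h_\mu(a)>0$. For the same reason, a positive proportion of the $A$-ergodic components of $\bar\mu$ have positive entropy.

By Theorem 2.1, these components live on special sets. By Lemma 3.4, some special $Z$ satisfies $0<\bar\mu(Z)=\mu(Z)$. $\square$

## 4. Uniform non-accumulation

**Theorem 4.1.** *Let $\nu$ be a probability measure on $\Omega$ with $h_U(\nu)>0$. Suppose $\nu$ is invariant and ergodic under some $a\in A$ with $\chi(a)=t^2$. Let $Z$ be a special set with $\nu(MZ)=0$. Then for every $\varepsilon>0$ there is an open set $\mathcal N\supset Z$ such that*
$$\limsup_{N\to\infty}\frac1N\sum_{j<N}(g^jb\nu)(\mathcal N)\le\varepsilon\qquad\text{for every }b\in A.$$

Write $Z=AW$, normalized as in Lemma 3.3, and choose $\rho_1$ for this presentation. A *line* is a set $s_0+c\ell\subset k$ with $c\ne0$. If $\ell=0$, lines are points. Implied constants below depend only on $Z$ and its presentation.

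The set $\tilde Z=(M\cap\mathrm{SL}_d(O))Z$ is compact and $g$-invariant. Define
$$f(y)=\sup\big(\{0\}\cup\{n\ge1:y\in G(q^{-n})\tilde Z\}\big).$$
Off $\tilde Z$, the function $f$ is finite and satisfies $|f(gy)-f(y)|\le2$.

Given integers $J\ge1$ and $T>5J$, call $y$ *bad* if
$$T\le f(y)<\infty\qquad\text{and}\qquad f(g^{2J}y)\ge f(y)-J.$$
So a bad point is close to $\tilde Z$ and does not move away from it quickly.

**Lemma 4.2.** *There are $\rho_0>0$ and $I\in\mathbb N$ with the following property. Let $J\ge1$, and let $T$ be large in terms of $J$. For every $y\in X$, the set $\{s\in B(\rho_0):u(s)y\text{ is bad}\}$ is a union of $I$ sets $S$, each satisfying:*

(a) *$S$ lies within distance $O(q^{5J-T})$ of a line;*

(b) *the intersection of $S$ with any line is covered by two balls of radius $O(q^{-J/3})$.*

*Proof.* Write $\tilde Z=CW$ with $C\subset M$ compact. Partition $C$ into sets $C_1,\dots,C_I$ with $C_i^{-1}C_i\subset M(\rho_1)$.

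Let $y'$ be bad, and put $\delta(y')=q^{-f(y')}$. Then $g^{2J}y'\in G(q^J\delta(y'))\tilde Z$. Factor the group element in $N^+N^-M$, absorb its $M$-part into $\tilde Z$, and apply $g^{-2J}$. This gives

$$y'=n_+n_-cw,\qquad |n_+-1|\le q^{-J}\delta(y'),\qquad|n_--1|\le q^{5J-T},\tag{3}$$

with $n_\pm\in N^\pm$, $c\in C$ and $w\in W$. Sort the parameters $s$ for which $u(s)y$ is bad according to a set $C_i$ containing $c$. Let $S$ be one of the resulting sets.

Take a nonempty subset $S'\subset S$. We use $S'=S$ for (a), and the intersection of $S$ with a line for (b). Choose a parameter in $S'$ at which $\delta(u(s)y)$ is largest. After translating, assume this parameter is $0$, and write $\delta=\delta(y)$.

For $s\in S'$, apply (3) twice:
$$y=n_+n_-cw,\qquad u(s)y=n_+'n_-'c'w'.$$
Conjugation by $c^{-1}$ preserves $N^\pm$ and $U$, with bounded distortion. It multiplies $s$ by a constant of absolute value $\asymp1$, and so takes lines to lines. We keep the letter $s$ for the rescaled parameter. Put $n=c^{-1}n_-c$.

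The two expressions give $w'=\sigma w$, where
$$\sigma=(c'^{-1}c)\,(c^{-1}n_-'c)^{-1}\,(c^{-1}n_+'c)^{-1}\,u(s)\,(c^{-1}n_+c)\,n .$$
If $\rho_0$ is small and $T$ is large, every factor lies in $G(\rho_1)$. Lemma 3.2(a) then gives $\sigma\in\Sigma(\rho_1)$. Moreover, for some $\eta\asymp q^{-J}\delta$ independent of $s$,

$$\sigma\equiv v\,u(s)\,n\pmod{G(\eta)},\qquad v\in M(\rho_1)N^-(\rho_1).$$

The first row of $v$ and the second column of $v^{-1}$ vanish off the diagonal. Apply Lemma 3.2(b) to the first row of $\sigma$ and to the second column of $\sigma^{-1}$. Put
$$\tilde s=\frac{s}{1+sn_{21}},\qquad \hat s=\frac{s}{1-s(n^{-1})_{21}}.$$
We obtain

$$\operatorname{dist}(\tilde s,\ell)\le\eta,\qquad \operatorname{dist}(\hat s,\ell)\le\eta,\tag{4}$$

$$\operatorname{dist}(\tilde sn_{2i},\Lambda_{1i})\le\eta,\qquad \operatorname{dist}(\hat sn_{i1},\Lambda_{i2})\le\eta\qquad(i\ge3).\tag{5}$$

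Since $|s-\tilde s|\ll q^{5J-T}$, part (a) follows from (4).

For (b) we may assume $\ell\ne0$. Replace each free entry $n_{ij}$ of $n$ by a nearest element of $\Lambda_{ij}$. The resulting matrix $n_0$ lies in $\Sigma$, since it is a product of root elements in the order $\prod_iu_{i1}\cdot u_{21}\cdot\prod_iu_{2i}$. So $cn_0w\in\tilde Z$.

On the other hand, $y=n_+cnw$ does not lie in $G(\delta/q)\tilde Z$, while $n_+\in G(\delta/q)$. Therefore some free entry satisfies

$$\operatorname{dist}(n_{ij},\Lambda_{ij})\gg\delta.\tag{6}$$

*Case 1: (6) holds for $n_{2i}$ with $i\ge3$.* Choose $\lambda\in\ell$ with $|\lambda-\tilde s|\le\eta$. Since $\Lambda_{1i}=\Lambda_{2i}$ is an $\ell$-space, (5) gives $|\lambda|\operatorname{dist}(n_{2i},\Lambda_{2i})\le\eta$. Hence $|s|=|\tilde s|\ll q^{-J}$ for all $s\in S'$.

*Case 2: (6) holds for $n_{i1}$ with $i\ge3$.* The same argument applies with $\hat s$.

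*Case 3: (6) holds for $e=n_{21}$.* If $|s|>\eta$, inverting in (4) gives
$$\operatorname{dist}(1/s+e,\ell)\le\eta/|s|^2.$$
Let $s,s'\in S'$ with $\eta<|s|\le|s'|$. They lie on a line through $0$, so $\lambda=s/s'$ belongs to $\ell$, and $|\lambda|\le1$. The identity
$$\lambda(1/s+e)-(1/s'+e)=(\lambda-1)e$$
gives $|\lambda-1|\operatorname{dist}(e,\ell)\le\eta/|s|^2$. Thus $|s|^2|s-s'|\ll q^{-J}$.

So, for some $\kappa\asymp q^{-J/3}$, all points of $S'$ outside $B(\kappa)$ are within $\kappa$ of one another. This proves (b). $\square$

*Proof of Theorem 4.1.*

**Step 1: a zero–one law.** Let $\mathcal L$ be either the family of points of $k$ or the family of lines. Put
$$\varphi(x)=\sup_{L\in\mathcal L}m_x(L),\qquad \varphi_\eta(x)=\sup_{L\in\mathcal L}m_x(L+B(\eta)).$$
The second supremum involves only finitely many subsets of $B(\rho)$, so $\varphi_\eta$ is measurable. The members of $\mathcal L$ meeting $B(\rho)$ form a compact family, because $k^\times/\ell^\times$ is compact when $\ell\neq0$. Hence $\varphi_\eta\downarrow\varphi$ as $\eta\to0$.

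We claim that either $\varphi=0$ almost everywhere or $\varphi=1$ almost everywhere. By invariance of $\nu$, the measure $m_{a^nx}$ is obtained by restricting $m_x$ to $B(\rho q^{-2n})$, normalizing, and dilating by $t^{2n}$.

If $m_x(L)>0$, the Lebesgue density theorem therefore gives $\varphi(a^nu(s)x)\to1$ for $m_x$-almost every $s\in L$. So if $\varphi$ is not almost everywhere zero, the invariant set $\{x:\varphi(a^nx)\to1\}$ has positive measure. By ergodicity it has full measure. Dominated convergence then gives $\int\varphi\,d\nu=1$, proving the claim.

Apply the claim to points. Since $h_U(\nu)>0$, almost every $m_x$ is non-atomic. We now decrease $\rho$ so that $\rho\le\rho_0$, which preserves non-atomicity. From here on, $\varphi$ refers to lines.

**Step 2: bad points are uniformly rare.** We show that $J$ and $T$ can be chosen so that

$$\nu\{x:bx\text{ is bad}\}\le\varepsilon/5\qquad\text{for all }b\in A.\tag{7}$$

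Since $\nu$ is $a$-invariant, we may assume $q^{-1}\le|\chi(b)|\le1$. The left side of (7) equals
$$\int m_x\{s:u(\chi(b)s)\,bx\text{ is bad}\}\,d\nu(x).$$

Suppose $\varphi=0$ almost everywhere, and take $J=1$. By Lemma 4.2(a), the integral is at most $I\int\varphi_\eta\,d\nu$, with $\eta=O(q^{-T})$. This is small for large $T$.

Suppose $\varphi=1$ almost everywhere. By Lemma 4.2(b), the integral is at most
$$2I\int\sup_s m_x(s+B(\eta))\,d\nu(x),\qquad \eta=O(q^{-J/3}).$$
By non-atomicity this is small for large $J$. We then choose $T$ as Lemma 4.2 requires.

Neither bound depends on $b$, so (7) follows.

**Step 3: drift.** Put $F=\max(f,T+4J)$ and $\mathcal N=\{f\ge T+5J\}$. For $y\notin\tilde Z$ we have

$$F(g^{2J}y)-F(y)\le5J\,\mathbf 1_{\rm bad}(y)-J\,\mathbf 1_{\mathcal N}(y).\tag{8}$$

Indeed, the left side is always at most $4J$. It is zero if $f(y)<T$. If $f(y)\ge T$ and $y$ is not bad, then $f$ decreases by more than $J$. In that case the left side is at most $0$, and it is at most $-J$ when $y\in\mathcal N$.

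For $\nu$-almost every $x$, no point $g^jbx$ lies in $\tilde Z$, because $\nu(MZ)=0$. Summing (8) along this orbit gives
$$\#\{j<N:g^jbx\in\mathcal N\}\le5\,\#\{j<N:g^jbx\text{ is bad}\}+\min(N,C(x)),$$
where $C(x)=J^{-1}\sum_{j<2J}F(g^jbx)<\infty$. Divide by $N$ and integrate. By (7) and dominated convergence, the upper limit is at most $\varepsilon$. $\square$

## 5. Proofs of Theorems A and B

Assuming positive dimension, we shall construct $\Omega$, $\nu$ and $a$ as in Theorem 4.1, together with $b\in A$, such that:

- $\chi(b)=1$, and every $b^n\nu$ with $n\ge0$ lives on $\Omega$;
- any weak limit $\mu$ of the averages $\frac1N\sum_{n<N}b^n\nu$ is invariant under a cocompact subgroup of $A$ containing $a$.

Lemma 2.2 then gives $h_U(\mu)\ge h_U(\nu)>0$. By Corollary 3.5 there is a special set $Z$ such that

$$\limsup_{N\to\infty}\frac1N\sum_{n<N}(b^n\nu)(\mathcal N)\ge\mu(Z)>0\quad\text{for every open }\mathcal N\supset Z.\tag{9}$$

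In each case this will contradict Theorem 4.1.

### Proof of Theorem A

For $0<c<1$, let $E(c)$ be the set of $(\alpha,\beta)\in O^2$ with $|Q|\,\|Q\alpha\|\,\|Q\beta\|\ge c$ for all $Q\ne0$. It is compact and symmetric in $\alpha,\beta$. Countably many translates of such sets cover $E$. Suppose $E(c)$ has positive upper box dimension.

Take $d=3$, $a=g$ and $g'=\operatorname{diag}(1,t^{-1},t)$. Put
$$x(\alpha,\beta)=\{(P_1+Q\alpha,\;Q,\;P_2+Q\beta):P_1,P_2,Q\in\mathbb F_q[t]\}.$$
Let $\Omega$ consist of the lattices with no nonzero vector of norm less than $c^{1/3}$. Let
$$Y=\{x\in X:(0,0,1)\in x,\ \ g^mg'^nx\in\Omega\text{ for all }m,n\ge0\}.$$
Then $Y$ is compact, $gY\subset Y$, and every point of $Y$ has an unbounded $A$-orbit.

For $(\alpha,\beta)\in E(c)$ we have $x(\alpha,\beta)\in Y$. Indeed, the product of the coordinates of a vector with $Q\ne0$ has absolute value at least $c$, and $A$ preserves that product. A nonzero vector with $Q=0$ keeps norm at least $1$ under $g^mg'^n$.

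**Constructing $\nu$.** There are $\delta>0$ and arbitrarily large $N$ for which $E(c)$ meets at least $e^{3\delta N}$ balls of radius $\rho q^{-2N}$. Select one point of $E(c)$ in each ball, and let $(\alpha,\beta)$ be uniformly distributed among the selected points.

Write $\alpha_n,\beta_n$ for the classes of $\alpha,\beta$ modulo $B(\rho q^{-2n})$. Then $H(\alpha_N,\beta_N)\ge3\delta N$, while $H(\alpha_0,\beta_0)$ is bounded. By the chain rule and subadditivity, after exchanging $\alpha$ and $\beta$ if necessary,

$$\sum_{n<N}H(\alpha_{n+1}\mid\alpha_n,\beta_n)\ge\delta N.\tag{10}$$

Let $\lambda_n$ be the distribution of $g^nx(\alpha,\beta)$. We have
$$g^nx(\alpha+s,\beta+s')=u(t^{2n}s)\,u_{32}(t^ns')\,g^nx(\alpha,\beta).$$
If $\rho q^{-n}\le\eta$, then $(\alpha_n,\beta_n)$ determines the $\mathcal P_\eta$-cell of $g^nx(\alpha,\beta)$. Given $(\alpha_n,\beta_n)$, the $\mathcal P$-cell determines $\alpha_{n+1}$, because $G(\rho)$ acts freely. Hence
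$$H_{\lambda_n}(\mathcal P\mid\mathcal P_\eta)\ge H(\alpha_{n+1}\mid\alpha_n,\beta_n).$$

Let $\nu'$ be a weak limit of $\frac1N\sum_{n<N}\lambda_n$ along these values of $N$. It is $g$-invariant and lives on $Y$. By (10), concavity and continuity, $H_{\nu'}(\mathcal P\mid\mathcal P_\eta)\ge\delta$ for every $\eta$. So $h_U(\nu')\ge\delta$ by (1).

The ergodic component of a point is determined by the backward Birkhoff averages of continuous functions. These averages are constant along $U$-orbits, since $g^{-1}$ contracts $U$. Thus $\nu'$ and its ergodic components have the same conditional measures $m_x$ almost everywhere. So some ergodic component $\nu$ lives on $Y$ and has $h_U(\nu)>0$.

**The contradiction.** Put $b=g'^2g^{-1}$. Then $\chi(b)=1$, and $b^n\nu=g'^{2n}\nu$ lives on $\Omega$. The group $\langle g,b\rangle$ is cocompact in $A$. Therefore (9) holds for some special $Z$.

For $d=3$ we have $M=A$, so $MZ=Z$. Points of $Z$ have bounded $A$-orbits, so $Z\cap Y=\emptyset$ and $\nu(MZ)=0$.

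Each $b^n\nu$ is $g$-invariant. Theorem 4.1 thus gives a single open set $\mathcal N\supset Z$ with $(b^n\nu)(\mathcal N)\le\mu(Z)/2$ for all $n$. This contradicts (9). $\square$

### Proof of Theorem B

For $0<c<1$, let $E_t(c)$ be the set of $\alpha\in t^{-1}O$ with $|Q|\,|Q|_t\,\|Q\alpha\|\ge c$ for all $Q\ne0$. Countably many translates of such sets cover $E_t$.

The set $E_t(c)$ is compact and invariant under the shift of coefficients. Its box dimension is its topological entropy divided by $\log q$. Suppose this is positive.

Let $\hat E$ be the set of two-sided series $\alpha=\sum_{n\in\mathbb Z}c_nt^{-n}$ for which the fractional part of every $t^m\alpha$, $m\in\mathbb Z$, lies in $E_t(c)$. By the variational principle and passage to the natural extension, $\hat E$ carries an ergodic measure $\lambda$ of positive entropy for multiplication by $t^2$.

We pass to $\mathrm{SL}_4$ by restriction of scalars; compare [HS]. Take $d=4$ and $\theta=t+t^{-1}$. The ring $R=\mathbb F_q[t,t^{-1}]$ is free over $\mathbb F_q[\theta]$, with basis $1,t$.

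For a series $\xi\in\mathbb F_q((t))$, put $\xi^*(t)=\xi(1/t)\in k$. Write $\alpha=\alpha^+-\alpha^-$, with $\alpha^+\in t^{-1}O$ and $\alpha^-\in\mathbb F_q[[t]]$. Define
$$x(\alpha)=\{(P+Q\alpha^+,\;Q,\;(P+Q\alpha^-)^*,\;Q^*):P,Q\in R\}.$$

This is an $\mathbb F_q[\theta]$-lattice of determinant $\pm(t-t^{-1})^2$. Dividing its first two coordinates by $t-t^{-1}$ puts it in $X$. This fixed rescaling commutes with $A$ and $U$, and we suppress it.

Put $a=\operatorname{diag}(t,t^{-1},t^{-1},t)$ and $z=\operatorname{diag}(t,t,t^{-1},t^{-1})$. Direct substitution gives
$$ax(\alpha)=x(t^2\alpha),\qquad zx(\alpha)=x(\alpha),\qquad u(s)x(\alpha)=x(\alpha+s)\quad(|s|<1).$$

**Forward orbits are bounded.** Let $\alpha\in\hat E$ and $n\ge0$. Suppose a vector of $g^nx(\alpha)$ has norm less than $c^{1/3}$. Its last two coordinates force $P,Q\in\mathbb F_q[t]$.

If $Q\ne0$, the product of its first, second and fourth coordinates has absolute value at least $|Q|\,|Q|_t\,\|Q\alpha^+\|\ge c$. This is impossible. So $Q=0$, and the first coordinate then forces $P=0$.

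Hence all these lattices lie in one compact $\mathrm{SL}_4(O)$-invariant set $\Omega$.

**Backward orbits are unbounded.** The lattice $g^{-2n}x(\alpha)$ contains $(t^{-n},0,t^{-n},0)$.

**The contradiction.** Let $\nu$ be the image of $\lambda$ under $\alpha\mapsto x(\alpha)$. It is $a$-invariant and ergodic.

Recall that $\rho=q^{-r}$. The coefficients $c_n$ with $n<r$ determine the $U(\rho)$-orbit of $x(\alpha)$. Given these coefficients, its $\mathcal P$-cell determines $c_r$ and $c_{r+1}$. Therefore
$$h_U(\nu)\ge H_\lambda(c_r,c_{r+1}\mid c_n,\ n<r)>0.$$

Put $b=ga^{-1}$. Then $\chi(b)=1$, and $b^n\nu=g^n\nu$ lives on $\Omega$. The group $\langle a,b,z\rangle$ is cocompact in $A$. So (9) holds for some special $Z$.

Every point of $MZ$ has a bounded two-sided $g$-orbit, so $\nu(MZ)=0$. Theorem 4.1, applied to the averages of $g^n\nu$, now contradicts (9). $\square$

## 6. Proof of Theorem C

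We use two classical facts about central simple algebras over global function fields.

- Brauer classes correspond to finitely supported families of local invariants in $\mathbb Q/\mathbb Z$ with sum zero. The index of a class equals its order. Extending the field multiplies each invariant by the local degree [We].
- Let $D$ be a central division algebra of degree $d$ over $\mathbb F_q(\pi)$, split at $\infty$. Then the norm-one group of any $\mathbb F_q[\pi]$-order in $D$ is a cocompact lattice in $\mathrm{SL}_d(\mathbb F_q((1/\pi)))$ [Ma, Ch. I, §3].

### A source of special sets

Let $F=\mathbb F_q(t)$, and let $\pi\in\mathbb F_q[t]$ be nonconstant. Put $\ell=\mathbb F_q((1/\pi))$. Suppose $D$ is a division algebra as in the second fact, with $D\otimes F=M_d(F)$. Its closure $\bar D$ in $M_d(k)$ is conjugate to $M_d(\ell)$. Define
$$Z(D)=\{h\Gamma:h\in G,\ h^{-1}E_{ii}h\in\bar D\text{ for all }i\}.$$

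Any two ordered complete systems of orthogonal rank-one idempotents in $M_d(\ell)$ are conjugate under $\mathrm{SL}_d(\ell)$. Hence $Z(D)=A\Sigma x$ for some $x$, where $\Sigma$ is a diagonal conjugate of $\mathrm{SL}_d(\ell)$.

The ring $\mathcal O(D)=D\cap M_d(\mathbb F_q[t])$ is an $\mathbb F_q[\pi]$-order. So $\Sigma x$ is compact, and $Z(D)$ is special.

The elements $1,t,\dots,t^{\deg\pi-1}$ form a basis both of $F/\mathbb F_q(\pi)$ and of $k/\ell$. Hence $F\cap\ell=\mathbb F_q(\pi)$, and

$$\bar D\cap\Gamma\subset\mathcal O(D).\tag{11}$$

### Proof of part 1

Take $\pi=t^d$ and $F_0=\mathbb F_q(\pi)$. The place $\pi=0$ has local degree $d$ in $F$.

To find a second such place, let $d'$ be the prime-to-$p$ part of $d$. Choose $m$ with $d'\mid q^m-1$, and let $\zeta$ generate $\mathbb F_{q^m}^\times$. By Kummer theory, $T^{d'}-\zeta$ is irreducible over $\mathbb F_{q^m}$. The remaining part of $F/F_0$ is purely inseparable. So the place defined by $\pi=\zeta$ also has local degree $d$.

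Let $D_0$ have invariants $1/d$ and $-1/d$ at these two places, and zero elsewhere. It is a division algebra of degree $d$, split at $\infty$ and split by $F$. Thus $Z(D_0)=A\Sigma x$ is special, and $\Lambda_{12}$ is uncountable.

Since $\Gamma$ is countable and $U\cap A=\{1\}$, a given $A$-orbit contains $u(s)x$ for only countably many $s$. So $Z(D_0)$ contains uncountably many $A$-orbits, all bounded. Compact $A$-orbits are special sets, so only countably many of these orbits are closed, by Lemma 3.4.

Let $m_0$ be the invariant probability measure on $\Sigma x$. For $c\in A$, the measure $cm_0$ is invariant under $u(\chi(c)\Lambda_{12})$. Hence $h_U(cm_0)>0$ whenever $\chi(c)\Lambda_{12}$ contains an element of absolute value $\rho$. This holds for a nonempty open set of $c$. By Lemma 2.2, the $A$-average of $m_0$ has positive entropy for $g$. $\square$

### Proof of part 2

Assume $p\nmid d$, and put $F_n=F_0^{p^n}$. These fields are purely inseparable over one another, so we identify their places.

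We construct division algebras $D_0\supset D_1\supset\cdots$, with $D_n$ central of degree $d$ over $F_n$ and split at $\infty$. We also choose distinct finite places $P_0,P_1,\dots$ such that:

$(*)$ The discriminant of the characteristic polynomial of every element of $\mathcal O(D_{n+1})$ vanishes at $P_n$.

Suppose $D_n$ is given. Divide its local invariants by $p$ in $\frac1d\mathbb Z/\mathbb Z$. This defines an algebra $D_{n+1}$ over $F_{n+1}$ with $D_{n+1}\otimes F_n\cong D_n$, and hence an embedding $D_{n+1}\subset D_n$.

At all but finitely many places, the completion of $\mathcal O(D_n)$ is a full matrix ring. Choose a new such place $P_n$. Let $L$ be the completion of $F_n$ there, with valuation ring $\mathfrak o$ and uniformizer $\varpi$. The completion of $D_{n+1}$ is conjugate to $M_d(L^p)$ inside $M_d(L)$.

The group $D_n^\times$ is dense in $\mathrm{GL}_d(L)$. So we may conjugate $D_{n+1}$ by an element of $D_n^\times$, and change basis by an element of $\mathrm{GL}_d(\mathfrak o)$, to make its completion equal to
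$$u(\varpi^{-1})\,M_d(L^p)\,u(\varpi^{-1})^{-1}.$$

Differentiation with respect to $\varpi$ kills $L^p$. Every $y$ in this algebra therefore satisfies
$$\frac{dy}{d\varpi}=-\varpi^{-2}[E_{12},y].$$
If also $y\in M_d(\mathfrak o)$, the left side is integral. The reduction of $y$ then commutes with the nonzero nilpotent matrix $E_{12}$, so it has a repeated eigenvalue. This proves $(*)$.

The sets $Z(D_n)$ decrease. Their intersection $Z_\infty$ is nonempty, compact and $A$-invariant.

Suppose a regular $a\in A$ fixes a point $y\in Z_\infty$. Write $Z(D_0)=AW$ with $W=\Sigma x$. Then $a$ also fixes a point of $W$. Some positive power of $a$ lies in $A(\rho_1)(A\cap\Sigma)$, and hence in $\Sigma$ by Lemma 3.2(a). Replacing $a$ by that power, we may assume its entries lie in the closure of $F_0$.

For each $n$, write $y=h_n\Gamma$ as in the definition of $Z(D_n)$. The entries of $a^{p^n}$ lie in the closure of $F_n$. By (11),
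$$h_n^{-1}a^{p^n}h_n\in\bar D_n\cap\Gamma\subset\mathcal O(D_n).$$

By the Frobenius identity, the discriminant of this element is $\Delta^{p^n}$, where $\Delta=\prod_{i<j}(a_i-a_j)^2$. The case $n=0$ shows that $\Delta$ is a nonzero element of $\mathbb F_q[\pi]$. By $(*)$, it vanishes at infinitely many places. This is a contradiction.

So no point of $Z_\infty$ is fixed by a regular element of $A$. By Lemma 3.4, $Z_\infty$ contains no special set. In particular, it contains no compact $A$-orbit and supports no almost homogeneous measure. $\square$

Since $A$ is abelian, $Z_\infty$ carries $A$-invariant ergodic probability measures. By Theorem 2.1, they all have zero entropy.
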